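\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{url,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\sqrt{-1}\,\partial\bar\partial}

\begin{document}

\title{On the Gap Problem for K\"ahler Manifolds with Nonnegative Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n\ge4$ we construct a complete K\"ahler metric on $\C^n$ that has nonnegative Ricci curvature, is not Ricci-flat, and has average scalar curvature $O(r^{-2}(\log r)^{-1/3})$ on the ball of radius $r$ about the origin. This disproves the gap conjecture of G.~Liu. The Ricci form comes from the Green function of a complex H\'enon map. We also show that if the Ricci curvature is quasi-positive, then average decay $o(r^{-2})$ is impossible, and average decay $O(r^{-2})$ forces Euclidean volume growth.
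\end{abstract}

\tableofcontents

\section{Introduction}

Gap theorems in K\"ahler geometry go back to Mok--Siu--Yau \cite{MSY}. They say that nonnegative curvature cannot decay too quickly unless it vanishes. For a complete noncompact K\"ahler manifold $(X,g,J)$ with scalar curvature $R$ and base point $o$, the decay is measured by the scale-invariant average
\[
 k(r)=r^2\fint_{B(o,r)}R\,dV .
\]

Under nonnegative bisectional curvature the sharp statement is known. After work of Chen--Zhu \cite{CZ} and Ni--Tam \cite{NT}, among others, Ni \cite{Ni12} proved that $\liminf_{r\to\infty}k(r)=0$ implies flatness. G.~Liu proposed the analogue for Ricci curvature.

\begin{conjecture}\cite[Conjecture 2]{Liu24}\label{conj}
A complete noncompact K\"ahler manifold with $\Ric\ge0$ and $\liminf_{r\to\infty}k(r)=0$ is Ricci-flat.
\end{conjecture}

Liu \cite{Liu24} proved this when the asymptotic volume ratio is close to one. He also proved it when the volume growth is Euclidean and the curvature tensor decays quadratically; see \cite{Liu25} for more on that class. Several neighbouring problems have been settled recently. Deng--Ji \cite{DJ} showed that complete Ricci-pinched K\"ahler manifolds of dimension at least two are compact or Ricci-flat, see also Liu--Ni \cite{LN}. Liu--Zhu \cite{LZ} constructed noncompactifiable K\"ahler threefolds with positive Ricci curvature. We know of no earlier counterexample to Conjecture \ref{conj}.

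We disprove the conjecture by solving a Monge--Amp\`ere equation on $\C^4$.

\begin{theorem}\label{main}
There are $\delta_0>0$ and a smooth nonconstant plurisubharmonic function $u_0>0$ on $\C^4$ with the following property. For each $\delta\in[0,\delta_0]$ there is a complete K\"ahler metric $g$ on $\C^4$ with $\det(g_{a\bar b})=e^{-\delta u_0}$ such that, for some $C$ and all $r\ge2$,
\[
 k(r)\le C(\log r)^{-1/3},\qquad \sup_{B(o,r)}u_0\le C(\log r)^{2/3}.
\]
\end{theorem}

The Ricci form of this metric is $\delta\D u_0\ge0$. Taking $\delta>0$ gives the counterexample.

\begin{corollary}\label{false}
For every $n\ge4$, $\C^n$ carries a complete K\"ahler metric with $\Ric\ge0$, $\Ric\not\equiv0$ and $\lim_{r\to\infty}k(r)=0$. Thus Conjecture \ref{conj} fails, even with a limit in place of the lower limit.
\end{corollary}

The case $\delta=0$ should be compared with the Liouville theorem of Ni--Tam \cite{NT} for nonnegative bisectional curvature.

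\begin{corollary}
There is a complete Ricci-flat K\"ahler metric on $\C^4$, with Euclidean volume form, that admits a smooth nonconstant plurisubharmonic function of sublogarithmic growth.
\end{corollary}

Here is the picture behind the construction. In coordinates $(x_1,x_2,x_3,w)$, put
\begin{equation}\label{henon}
 f_{-1}=x_1x_2x_3,\qquad f_0=w,\qquad f_{j+1}=f_j^2-f_{j-1}.
\end{equation}
As $r$ increases, the metric passes through a sequence of regimes. In the $j$-th it resembles the flat orbifold $\C\times\C^3/(\mathbb Z/2^j)^2$, on which $f_j$ grows linearly and $f_{j-1}$ grows cubically. During this regime the term $f_{j-1}$ catches up with $f_j^2$, and then $f_{j+1}$ becomes the function of linear growth. The Ricci potential is close to $\delta2^{-j}\log|f_j|$, so $k(r)$ is halved at each change of regime.

The method has features in common with the proof of the splitting theorem of Xu--Zhang \cite{XZ} for K\"ahler--Ricci shrinkers with $\Ric\ge0$. They control a rescaled limit with no curvature bound, by combining a one-sided bound on the metric with an exact identity for volume forms. Convexity along a holomorphic flow supplies the signs, and the Bochner formula gives flatness. Similar ingredients appear in our construction at every scale, with the Fano fibration replaced by the map $(f_{j-1},f_j)$ and the soliton flow by the torus action on its fibres. Here the volume identity is the Monge--Amp\`ere equation itself, so Berndtsson's theorem is not needed. The main new estimate is Proposition \ref{grad}, which is uniform in the order of the orbifold group.

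A single change of regime is modelled on the Calabi--Yau metrics of Y.~Li \cite{Li19}, Conlon--Rochon \cite{CR} and Sz\'ekelyhidi \cite{Sz19}, for which a nonlinear polynomial has linear growth. We do not use their existence theorems. Iterating inward with a new normalization at each scale follows Caffarelli \cite{Caf} and Sz\'ekelyhidi \cite{Sz20}. The use of a bounded plurisubharmonic comparison function in Lemma \ref{integral} is in the spirit of Guo--Phong--Song--Sturm \cite{GPSS}.

The Ricci form of our examples has rank at most one. The next theorem shows that it has to be degenerate everywhere.

\begin{theorem}\label{positive}
Let $X$ be a complete connected noncompact K\"ahler manifold with $\Ric\ge0$, and with $\Ric>0$ at some point. Suppose that $\kappa=\limsup_{r\to\infty}k(r)$ is finite. Then $\kappa>0$, and $X$ has Euclidean volume growth.
\end{theorem}

For quasi-positive bisectional curvature the two conclusions are due to Ni \cite{Ni12} and Liu \cite{Liu16}. As in \cite{XZ}, we read $\Ric\ge0$ as semipositivity of $K_X^{-1}$, and we follow the logarithmic volume density of an $L^2$ metric on adjoint sections as the scale tends to infinity. The use of $L^2$ estimates for such gap problems goes back to Ni \cite{Ni98}, and the dimension count to Colding--Minicozzi \cite{CM} and P.~Li \cite{PLi}. For holomorphic functions under $\Ric\ge0$, a count of the sharp order was obtained by H.~Wang \cite{HW}.

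We do not decide Conjecture \ref{conj} in dimensions two and three. Our examples also say nothing about the case of Euclidean volume growth, see Remark \ref{volume}.

\section{Preliminaries}

For a K\"ahler form $\omega=\sqrt{-1}g_{a\bar b}dz^a\wedge d\bar z^b$ we write $\det\omega=\det(g_{a\bar b})$. Then $\Ric(\omega)=-\D\log\det\omega$, $\Delta=2\tr_\omega\D$ and $R=2\tr_\omega\Ric(\omega)$. The Euclidean form is $\omega_E$. We use the following standard estimates.

\begin{lemma}\label{std}
Let $B=B(q,d)$ be a ball in a complete manifold with $\Ric\ge-d^{-2}$, and let $aB=B(q,ad)$ with $0<a<1$. The following hold with constants depending only on $a$ and the dimension.
\begin{enumerate}
\item $\Vol B\le C\Vol(aB)$.
\item There is $\zeta\in C_c^\infty(B)$ with $0\le\zeta\le1$, $\zeta=1$ on $aB$ and $d|\nabla\zeta|+d^2|\Delta\zeta|\le C$. Hence $\fint_{aB}\Delta F\le Cd^{-2}\fint_B|F|$ for subharmonic $F$.
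\item If $F>0$ is harmonic on $B$, then $|\nabla F|\le CF/d$ on $aB$.
\item If $F\ge0$ is continuous and $\Delta F\ge-Kd^{-2}F$ weakly on $B$, then $\sup_{aB}F\le C(K)\fint_BF$.
\item $\fint_B|F-\fint_BF|\le Cd\fint_B|\nabla F|$.
\end{enumerate}
\end{lemma}
\begin{proof}
These are the Bishop--Gromov inequality, the cutoff functions of \cite[Theorem 6.33]{CC96}, the gradient estimate of \cite{CY75}, the mean value inequality of \cite{LS,LT}, and the Poincar\'e inequality of \cite{Bus}.
\end{proof}

\begin{lemma}\label{reg}
Let $\mathbb B\subset\C^n$ be a ball and $\Sigma\subsetneq\mathbb B$ an analytic subset, possibly empty. Let $\omega$ be a K\"ahler form on $\mathbb B\setminus\Sigma$ with
\[
 K^{-1}\omega_E\le\omega\le K\omega_E,\qquad \Ric(\omega)=-\lambda\omega+\D u,
\]
where $0\le\lambda\le1$ and $u\in C^\infty(\mathbb B)$. Then $\omega$ extends smoothly to $\mathbb B$. Its derivatives have interior bounds depending only on $\mathbb B$, $K$ and bounds for $u$ and its derivatives.
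\end{lemma}
\begin{proof}
The bounded form $\omega$ is closed across $\Sigma$. On a smaller ball it therefore equals $\D\varphi$, with $\varphi$ bounded in $W^{2,q}$ for every finite $q$. The function $\log\det\omega-\lambda\varphi+u$ is bounded and pluriharmonic off $\Sigma$, so it extends pluriharmonically. Thus $\varphi$ has bounded Laplacian and solves a Monge--Amp\`ere equation with positive H\"older right-hand side. By Y.~Wang's theorem \cite{YW}, such a weak solution is $C^{2,\alpha}$ with an interior estimate. Schauder theory gives the rest.
\end{proof}

We next collect the facts about the polynomials \eqref{henon}. All of them vanish at the origin $o$, and $df_{j-1}\wedge df_j$ is independent of $j$. Define $P_{-1}(a,b)=b$, $P_0(a,b)=a$ and $P_{j+1}=P_j^2-P_{j-1}$. For $j\ge0$ the polynomial $P_j$ is monic of degree $2^j$ in $a$. Since the recursion is reversible,
\[
 x_1x_2x_3=P_j(f_{j-1},f_j),\qquad w=P_{j-1}(f_{j-1},f_j).
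\]
Put $m_j=\max(1,|f_{j-1}|,|f_j|)$. Then $2m_{j+1}\le(2m_j)^2$, so
\begin{equation}\label{green}
 2^{-j}\log(2m_j)\searrow G\ge0 .
\end{equation}
The function $G$ is the pullback by $(f_{-1},f_0)$ of the forward Green function of the H\'enon map $(a,b)\mapsto(b,b^2-a)$. It is continuous and plurisubharmonic, and it is pluriharmonic on $\{G>0\}$ \cite{BS,HO}.

\begin{lemma}\label{escape}
Let $j\ge0$. The roots of $P_j(\cdot,b)$ have modulus at most $3\max(1,|b|^{1/2})$. Wherever $|f_j|\ge3\max(1,|f_{j-1}|^{1/2})$, we have $G\ge2^{-j}\log(|f_j|/2)$.
\end{lemma}
\begin{proof}
Suppose $t_{i+1}=t_i^2-t_{i-1}$ and $|t_i|\ge3\max(1,|t_{i-1}|^{1/2})$. Then $|t_{i+1}|\ge\frac89|t_i|^2$, and the same hypothesis holds at $i+1$. Apply this inductively to the sequences $P_i$ and $f_i$.
\end{proof}

Fix a smooth convex function $\chi$ with $\chi=2$ on $(-\infty,1]$ and $\chi(t)=t$ for $t\ge3$. Set
\[
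 u_0=\chi(G),\qquad u=\delta u_0,\qquad 0\le\delta\le10^{-3}.
\]
Then $u_0$ is smooth, positive, plurisubharmonic and nonconstant. It is invariant under the complexification of the torus $T^2$ of diagonal matrices in $SU(3)$, acting on $(x_1,x_2,x_3)$.

For $J\ge1$ and $\ell\ge100$ consider the bounded pseudoconvex open set
\[
 D_{J,\ell}=\bigl\{|f_J|<e^\ell,\ \ |x_k|^{1/2^J}<e^{2\ell/3}\ \ (k=1,2,3)\bigr\}\subset\C^4 .
\]
The map $(x_1,x_2,x_3,f_J)$ sends it properly to a polydisc.

\begin{lemma}\label{exist}
There is a unique smooth function $\varphi$ on $D_{J,\ell}$ such that $\omega=\omega_{J,\ell}=\D\varphi$ is a K\"ahler form, complete on each component, with
\begin{equation}\label{MA}
 \det\omega=e^{\varphi-u}.
\end{equation}
It is $T^2$-invariant, depends continuously on $\ell$ in $C^\infty_{\rm loc}$, and satisfies $\Ric(\omega)\ge-\omega$.
\end{lemma}
\begin{proof}
The Ricci bound follows from \eqref{MA}. Exhaust $D_{J,\ell}$ by smoothly bounded strictly pseudoconvex open sets. On each of them, Cheng--Yau \cite[Section 4]{CY80} give a complete solution $\omega_m=\D\varphi_m$ of \eqref{MA} with $\varphi_m\to+\infty$ at the boundary. By Yau's Schwarz lemma \cite{Yau}, $\omega_m$ dominates fixed multiples of $\omega_E$ and of the pullback of the Poincar\'e metric of the polydisc. On a Euclidean ball of radius $d$ about $q$, the maximum principle for $\varphi_m+5\log(d^2-|\cdot-q|^2)$ bounds $\varphi_m(q)$ from above. So the $\omega_m$ are locally uniformly equivalent to $\omega_E$. By Lemma \ref{reg} a subsequence converges to a solution, which is complete by the Schwarz bound.

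If $\varphi'$ is another solution, then $F=\varphi'-\varphi$ satisfies $\Delta_\omega F\ge8(e^{F/4}-1)$. The generalized maximum principle \cite{CY75} gives $F\le0$, and uniqueness follows by symmetry. Uniqueness implies invariance. It also implies continuity, because the estimates above are locally uniform in $\ell$.
\end{proof}

\section{K\"ahler metrics on $\C^4$ and the H\'enon map}

Throughout this section $\omega=\D\varphi$ is one of the metrics $\omega_{J,\ell}$. Constants never depend on $J$, $\ell$ or $\delta$, nor on the level $j$ below, unless we say so.

\subsection{Frames and the volume identity}

\begin{definition}
A frame of level $j\ge0$ is a tuple $(r,W,A_1,A_2,A_3)$ of positive numbers with $r\le1\le W$. Given a frame, put $N=2^j$, $Z=A_1A_2A_3$, and
\[
 y=\frac{f_j}{W},\qquad z=\frac{f_{j-1}}{Z},\qquad s=\frac{f_{j+1}}{W^2}=y^2-\frac{Z}{W^2}z,\qquad v_k=\frac{|x_k|^{1/N}}{A_k},
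\]
\[
 p=v_1v_2v_3,\qquad \hat\omega=r^{-2}\omega,\qquad \hat u=u-\delta\chi\Bigl(\frac{\log W}{N}\Bigr),
\]
\[
 h=\varphi+\log(r^{-8}N^4Z^2W^2)-\delta\chi\Bigl(\frac{\log W}{N}\Bigr).
\]
For $\Lambda\ge1$ let $\Pi_\Lambda=\{|y|,v_1,v_2,v_3\le\Lambda\}\subset\C^4$. The frame is $\Lambda$-bounded if
\begin{equation}\label{num}
 W\le\Lambda Z^2,\qquad Z\le\Lambda W^2,
\end{equation}
and moreover $h(o)\le\Lambda$ and $B_\omega(o,r)\subset\Pi_\Lambda$.
\end{definition}

Let $z_1(y),\dots,z_N(y)$ be the roots of $P_j(Z\,\cdot,Wy)$. By Lemma \ref{escape},
\begin{equation}\label{roots}
 p=\prod_{i=1}^N|z-z_i(y)|^{1/N},\qquad |z_i(y)|\le3(\Lambda W/Z^2)^{1/2}\quad\text{for }|y|\le\Lambda .
\end{equation}
For $(\xi_1,\xi_2,\xi_3,y)\in\C^4$ with $\xi_1\xi_2\ne0$, let $E(\xi,y)$ be the unique point of $\C^4$ with the given value of $y$ and
\[
 x_1=(A_1\xi_1)^N,\qquad x_2=(A_2\xi_2)^N,\qquad z=\xi_1\xi_2\xi_3 .
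\]
The map $E$ is a local biholomorphism onto $\{x_1x_2\ne0\}$. With $\tau_k=\log\xi_k$,
\begin{align*}
 E^*(dx_1\wedge dx_2\wedge dx_3\wedge dw)&=N^2ZW\,d\tau_1\wedge d\tau_2\wedge dz\wedge dy\\
 &=N^2ZW\,d\xi_1\wedge d\xi_2\wedge d\xi_3\wedge dy.
\end{align*}
We write $\det'$ for determinants in either of the coordinate systems $(\tau_1,\tau_2,z,y)$ and $(\xi,y)$. Equation \eqref{MA} becomes the volume identity
\begin{equation}\label{vol}
 {\det}'\hat\omega=e^{h-\hat u}.
\end{equation}

\begin{lemma}\label{sub}
Assume \eqref{num}. On $\Pi_\Lambda$, with constants depending only on $\Lambda$, we have $|z|+|s|\le C$ and
\begin{equation}\label{uhat}
 G\le\frac{\log W+C}{N},\qquad |\hat u|\le\frac\delta N\bigl(C+\bigl|\log|s|\bigr|\bigr).
\end{equation}
There is a continuous plurisubharmonic function $\psi$ on $\C^4$, smooth off an algebraic hypersurface, such that $0\le\psi\le C$ on $\Pi_\Lambda$ and, off that hypersurface,
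\begin{equation}\label{psi}
 {\det}'\D\psi\ge c\,(p|zs|)^{-1/24}e^{-\hat u}\quad\text{on }\Pi_\Lambda .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{roots}, $|z|\le p+\max|z_i|\le C$, and hence $|s|\le C$. The bound for $G$ is \eqref{green} at index $j+1$. If $W^2|s|\ge3(\Lambda W)^{1/2}$, Lemma \ref{escape} gives $NG\ge\log W+\frac12\log(|s|/2)$. Otherwise $\log W\le C+|\log|s||$, while $G\ge0$. In both cases
\begin{equation}\label{Gosc}
 |NG-\log W|\le C+\bigl|\log|s|\bigr|.
\end{equation}
Since $\chi$ is $1$-Lipschitz, \eqref{uhat} follows.

Define $\psi=v_1+v_2+v_3+\beta(z,y)$, where
\[
 \beta=|y|+\frac1N\sum_i|z-z_i(y)|+|z|+\sum_\pm\bigl|y\pm(Zz/W^2)^{1/2}\bigr| .
\]
The two sums are continuous, and they are plurisubharmonic away from the branch loci. So they are plurisubharmonic everywhere. Using first the first two terms of $\beta$ and then the last two, the arithmetic--geometric mean inequality gives
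\[
 \det\D\beta\ge\max\Bigl(\frac1{16|y|p},\ \frac1{8|z||s|^{1/2}}\Bigr)\ge c\,p^{-5/6}|z|^{-1/6}|s|^{-1/12}.
\]
For fixed $(z,y)$, the complex Hessian of $v_1+v_2+v_3$ in $(\tau_1,\tau_2)$ has determinant
\[
 (v_1v_2+v_1v_3+v_2v_3)/16\ge c\,p^{2/3}.
\]
By the Schur complement formula, $\det'\D\psi$ is at least the product of these two determinants. Hence it is at least $c(p|zs|)^{-1/12}$. As $e^{-\hat u}\le C|s|^{-\delta}$, we obtain \eqref{psi}.
\end{proof}

\begin{lemma}\label{initial}
There is an absolute constant $C_0$ such that the frame $r=1$, $W=e^\ell$, $A_k=e^{2\ell/3}$ of level $J$ is $C_0$-bounded for $\omega_{J,\ell}$, and $|\nabla\varphi|_\omega\le C_0$ on $B_\omega(o,1)$.
\end{lemma}
\begin{proof}
For this frame $D_{J,\ell}=\{|y|,v_k<1\}$, $s=y^2-z$ and $\D h=\hat\omega$.

We first show $h\ge-C$. Let $h_m$ correspond to $\varphi_m$ in the proof of Lemma \ref{exist}. Choose a nonzero polynomial $H$ that vanishes on the hypersurface of Lemma \ref{sub} and on $\{x_1x_2=0\}$, with $|H|\le1$ on $D_{J,\ell}$. The function $h_m-\psi-\eps\log|H|$ attains its minimum at a point where $H\neq0$. There $\D h_m\ge\D\psi$, so $h_m\ge-C$ at that point by \eqref{vol} and \eqref{psi}. Hence $h_m\ge-C+\eps\log|H|$ everywhere. Let $\eps\to0$ and $m\to\infty$.

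Next consider the compact piece of curve $\{x_1=x_2=x_3,\ y=0,\ |z|\le\frac18\}$. It lies in $D_{J,\ell}$ and contains $o$. By \eqref{roots}, each of its boundary points is $E(\xi,0)$ with all $|\xi_k|$ within $10^{-2}$ of $\frac12$. The ball of radius $\frac1{10}$ about $(\xi,0)$ is mapped by $E$ into $D_{J,\ell}\cap\{|s|\ge\frac1{25}\}$, and there $\det'\D h\ge ce^h$. The barrier used in Lemma \ref{exist} gives $h\le C$ at its centre. The maximum principle on the curve gives $h(o)\le C$.

Finally, $\Delta h=8$, so $h+C-4t^2$ is harmonic on $D_{J,\ell}\times\R$. It is positive for $|t|\le1$. Lemma \ref{std}(3) gives $|\nabla h|\le C(h+C)$, and we integrate this along geodesics from $o$.
\end{proof}

\subsection{The gradient estimate}

Fix a $\Lambda$-bounded frame. In this subsection and the next, all metric quantities refer to $\hat\omega$, which has $\Ric\ge-r^2\ge-1$. Write $B_a=B(o,a)$ and $d\nu=dV/\Vol B_1$. By Lemma \ref{initial}, $|\nabla h|\le C_0$ and $h\le\Lambda+C_0$ on $B_1$. Constants may depend on $\Lambda$ and on the radius $a<1$ in a statement.

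\begin{lemma}\label{integral}
Let $\alpha=1/96$. On $B_a$ we have $|\nabla y|+|\nabla z|\le C$, and
\[
 \int_{B_a}\Bigl((p|zs|)^{-\alpha}+|\nabla v_k|^2+|\nabla\log v_k|^{3/2}+\bigl|\nabla\log|z|\bigr|^{3/2}\Bigr)d\nu\le C .
\]
\end{lemma}
\begin{proof}
The first assertion follows from Lemma \ref{std}(3). By \eqref{vol}, \eqref{psi} and the arithmetic--geometric mean inequality, $\Delta\psi\ge c(p|zs|)^{-\alpha}$ as measures on $B_1$. Lemma \ref{std}(2) bounds the first integral.

Let $v$ be $v_k$ or $|z|$. Then $\int_{B_a}v^{-\alpha}d\nu\le C$. For $b>0$ the bounded function $v^b$ satisfies $\Delta v^b\ge b^2v^b|\nabla\log v|^2$, so
\[
 \int_{B_a}v^b|\nabla\log v|^2d\nu\le C(b).
\]
Take $b=2$ for the second integral. For the last two, take $b=\alpha/3$ and use H\"older's inequality.
\end{proof}

The functions $v_k$ are not moduli of holomorphic functions on $B_1$, so Lemma \ref{std}(3) does not bound their gradients. We locate their zero sets by moment maps. For $k\ne l$, let $V_{kl}$ generate the flow $x_k\mapsto e^{Nt}x_k$, $x_l\mapsto e^{-Nt}x_l$, and put $\mu_{kl}=V_{kl}(\varphi)/2r^2$. The field $V_{kl}$ preserves $u$ and the Euclidean volume, and $\varphi$ is $T^2$-invariant. Therefore
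\begin{equation}\label{moment}
 \nabla\mu_{kl}=V_{kl},\qquad \Delta\mu_{kl}=2r^2\mu_{kl},\qquad V_{kl}(\log v_k)=1,\qquad V_{kl}(z)=0 .
\end{equation}
Also $\mu_{kl}(o)=0$ and $\mu_{kl}=-\mu_{lk}$. For $0<\sigma\le1$ put $S_\sigma=\{\min_{k\ne l}|\mu_{kl}|\le\sigma\}$.

\begin{lemma}\label{mom}
The following hold on $B_a$.
\begin{enumerate}
\item $|V_{kl}|\le C$.
\item If $\mu_{kl}(q)\ge\sigma$, then $|\log v_k|+|\nabla\log v_k|\le C_\sigma$ at $q$.
\item $\nu(B_a\cap S_\sigma)\le C\sigma^{1/3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) In the coordinates $(\tau_1,\tau_2,z,y)$ we have $V_{13}=\partial/\partial\operatorname{Re}\tau_1$. Cramer's rule and Hadamard's inequality give
\[
 |V_{13}|\le C({\det}'\hat\omega)^{1/2}|d\tau_2||dz||dy|\le C|s|^{-\delta/2}|\nabla\log v_2| .
\]
By Lemma \ref{integral}, the right-hand side is bounded in $L^1(\nu)$ on a slightly larger ball. By \eqref{moment} and the Bochner formula, $|V_{13}|$ is subharmonic, so Lemma \ref{std}(4) bounds it. The same argument applies to $V_{23}$, and $V_{12}=V_{13}-V_{23}$.

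(2) A flow line of $V_{kl}$ starting in $\{x_k=0\}\cap D_{J,\ell}$ stays in $D_{J,\ell}$ and converges there as $t\to+\infty$. Along it $\varphi$ is convex and bounded, hence nonincreasing; compare \cite[Lemma 3.3]{XZ}. Thus $\mu_{kl}\le0$ on $\{x_k=0\}$. By (1), $x_k$ has no zero in $B(q,c\sigma)$. The function $\log(2\Lambda/v_k)$ is positive and harmonic on this ball, and its average is at most $C_\sigma$ by Lemma \ref{integral}. Now use Lemma \ref{std}(3) and (4).

(3) The bounded function $(\mu_{kl}^2+\sigma^2)^{1/2}$ is subharmonic. Its Laplacian is at least $|V_{kl}|^2/3\sigma$ on $S=B_a\cap\{|\mu_{kl}|\le\sigma\}$. So $\int_S|V_{kl}|^2d\nu\le C\sigma$. Since $|V_{kl}||\nabla\log v_k|\ge1$,
\[
 \nu(S)\le\Bigl(\int_S|V_{kl}|^2d\nu\Bigr)^{1/3}\Bigl(\int_S|\nabla\log v_k|\,d\nu\Bigr)^{2/3}\le C\sigma^{1/3}.\qedhere
\]
\end{proof}

The point of the next estimate is that $C$ does not depend on $\eta$.

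\begin{proposition}\label{grad}
There is $C=C(\Lambda)$ with the following property. For each $\eta\in(0,1)$ there is $\eps=\eps(\Lambda,\eta)>0$ such that, if $W/Z^2\le\eps$, then
\[
 |\nabla v_k|\le C\quad\text{on }B_{1/2}\cap\{|z|\ge\eta\}.
\]
\end{proposition}
\begin{proof}
Fix $0<\sigma\le\frac12$ and $L\ge1$ with $e^{-L}\le\eta/2$. By \eqref{roots} we may take $\eps$ so small that $|z|/2\le p\le2|z|$ on $U=B_1\cap\{|z|>e^{-3L}\}$. Then $\log v_k$ and $\log p$ are harmonic on $U$.

Let $q\in B_{3/4}$ with $|z(q)|\ge e^{-2L}$. On $B(q,c|z(q)|)$ the ratio $|z/z(q)|$ lies in $[\frac12,2]$. Applying Lemma \ref{std}(3) there to $\log(2\Lambda/v_k)$ and to $\log(8p/|z(q)|)$, we get
\begin{equation}\label{crude}
 |\nabla v_k|\le C/|z|,\qquad|\nabla p|\le C\qquad\text{at }q.
\end{equation}
If $q\notin S_\sigma$, then Lemma \ref{mom}(2) applies to at least two of the three indices. The remaining $v_k$ equals $p$ divided by the other two. Hence
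\begin{equation}\label{fine}
 |\nabla v_k|(q)\le C_\sigma\quad(k=1,2,3)\qquad\text{if }q\notin S_\sigma .
\end{equation}

Put $t=\log|z|$ and $\mathcal A=\{-2L\le t\le-L\}$. Let $\gamma$ be the convex $C^{1,1}$ function that vanishes on $(-\infty,-2L]$ and has $\gamma''=L^{-1}\mathbf 1_{[-2L,-L]}$. Let $H\ge0$ be a smooth function of the $\mu_{kl}$. By \eqref{moment}, $\langle\nabla H,\nabla t\rangle=0$. So for a cutoff $\zeta_1$ that equals $1$ on $B_{3/4}$ and is supported in $B_{7/8}$,
\[
 \frac1L\int_{\mathcal A}\zeta_1H|\nabla t|^2d\nu=\int\zeta_1H\,\Delta\gamma(t)\,d\nu=-\int H\gamma'(t)\langle\nabla\zeta_1,\nabla t\rangle\,d\nu .
\]
Take first $H=1$, and then $\mathbf 1_{S_\sigma}\le H\le\mathbf 1_{S_{2\sigma}}$. Since $0\le\gamma'\le1$, Lemmas \ref{integral} and \ref{mom}(3) give
\begin{equation}\label{flux}
 \int_{\mathcal A\cap B_{3/4}}|\nabla t|^2d\nu\le CL,\qquad
 \int_{\mathcal A\cap B_{3/4}\cap S_\sigma}|\nabla t|^2d\nu\le CL\sigma^{1/9}.
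\end{equation}

Let $Q=|\nabla v_k|^2$. Locally on $U$, $v_k$ is the modulus of a holomorphic function without critical points. So $\Delta v_k^2=4Q$, and the Bochner formula gives $\Delta\log Q\ge-2$. Take a cutoff $\zeta$ as in Lemma \ref{std}(2), equal to $1$ on $B_{5/8}$ and supported in $B_{3/4}$. Set
\[
 F=\log(\zeta^2Q)+v_k^2-K .
\]
Then $\Delta F\ge4Q-C\zeta^{-2}$. We can therefore fix $K=K(\Lambda)$ so that $\Delta F\ge1$ on $\{F>0\}$. This gives $\Delta F_+\ge\mathbf 1_{\{F>0\}}$ weakly on $U$.

Test this inequality with $\vartheta(t/L)$, where $\vartheta\ge0$ is smooth, vanishes on $(-\infty,-2]$ and equals $1$ on $[-1,\infty)$. On $\mathcal A$ we have $F_+\le CL$ by \eqref{crude}, and on $\mathcal A\setminus S_\sigma$ we have $F_+\le C_\sigma$ by \eqref{fine}. Thus \eqref{flux} yields
\[
 \nu\bigl(\{F>0,\ t\ge-L\}\bigr)\le\frac C{L^2}\int_{\mathcal A\cap B_{3/4}}F_+|\nabla t|^2d\nu\le\frac{C_\sigma}L+C\sigma^{1/9}.
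\]

Finally let $q\in B_{1/2}$ with $|z(q)|\ge\eta$. On $B(q,c\eta)$ we have $\Delta Q\ge-2Q$ and $Q\le C\eta^{-2}$, and $Q\le e^K$ outside $\{F>0\}$. By Lemma \ref{std}(1) and (4),
\[
 Q(q)\le Ce^K+C_\eta\bigl(C_\sigma/L+\sigma^{1/9}\bigr).
\]
Choose $\sigma$ and then $L$ so that the last term is at most $1$. This determines $\eps$.
\end{proof}

\begin{lemma}\label{small}
For each $b>0$ there is $\sigma=\sigma(\Lambda,b)>0$ with the following property. Suppose $q\in B_{1/4}$ satisfies $\eta\le|z(q)|\le\sigma$ and $|\mu_{kl}(q)|\le\sigma$ for all $k,l$. If $W/Z^2\le\eps(\Lambda,\eta)$, then $v_k(q)\le b$ for all $k$.
\end{lemma}
\begin{proof}
Suppose $v_k(q)>b$, and let $l\ne k$. By Lemma \ref{mom}(1), the flow line of $V_{lk}$ from $q$ stays in $B_{1/2}$ for a fixed time $c$. Along it $z$ is constant, so Proposition \ref{grad} gives $|V_{lk}|\ge v_k/|\nabla v_k|\ge cb$. At its endpoint $\mu_{lk}\ge cb^2-\sigma$. If $\sigma\le cb^2/2$, Lemma \ref{mom}(2) gives $v_l\ge c_b$ at the endpoint, and hence at $q$ with a smaller $c_b$. So $p(q)\ge bc_b^2$. For small $\sigma$ this contradicts $p(q)\le2|z(q)|\le2\sigma$.
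\end{proof}

\subsection{Passing to a smaller scale}

We now show that the constant $\Lambda$ improves to an absolute one.

\begin{proposition}\label{step}
There is an absolute constant $\Lambda_0$ with the following property. For each $\Lambda$ there are positive constants $C_\Lambda,b_0,\theta_0$, and for each $0<\theta\le\theta_0$ there is $\eps>0$, such that every $\Lambda$-bounded frame with
\[
 \max(\delta,\ 1/W,\ W/Z^2)\le\eps
\]
satisfies the following.
\begin{enumerate}
\item For some $a_1,\dots,a_4\in[C_\Lambda^{-1},C_\Lambda]$, the frame
\[
 (\theta r,\ \theta a_4W,\ \theta a_1A_1,\ \theta a_2A_2,\ \theta a_3A_3)
\]
of the same level is $\Lambda_0$-bounded.
\item Every connected subset of $\{|y|,v_1,v_2,v_3\le b_0\}$ containing $o$ lies in $B_\omega(o,r)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take any sequence of metrics and $\Lambda$-bounded frames, of arbitrary levels, along which $\delta$, $1/W$ and $W/Z^2$ tend to zero. It suffices to prove the conclusions along a subsequence, with $C_\Lambda,b_0,\theta_0$ depending only on $\Lambda$. We suppress the index, and ``eventually'', $\limsup$ and $o(1)$ refer to this sequence. We may assume that $r^2\to\lambda$ and $Z/W^2\to c_\infty$. Put
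\[
 \Sigma=\{\xi_1\xi_2\xi_3(y^2-c_\infty\xi_1\xi_2\xi_3)=0\}\subset\C^4 .
\]
Call a point $\eta$-regular if $|z|\ge\eta$ and $|s|\ge\eta$. By Lemma \ref{integral}, the remaining points of $B_{3/4}$ have $\nu$-measure at most $C\eta^\alpha$. Hence every ball of radius $\tau\le\frac14$ centred in $B_{1/2}$ contains an $\eta(\tau)$-regular point.

\smallskip
\emph{Step 1: the limit metric.}
Work on a compact subset of $\C^4\setminus\Sigma$, and pull back by $E$. There $v_1=|\xi_1|$ and $v_2=|\xi_2|$. By \eqref{roots}, $v_3$ is the modulus of the holomorphic function $\xi_3\prod_i(1-z_i/z)^{1/N}$, which converges to $\xi_3$. By \eqref{Gosc}, $G$ is eventually positive, hence pluriharmonic, and it has bounded oscillation. So $\hat u\to0$ smoothly. Proposition \ref{grad} and Lemma \ref{integral} bound $E^*\hat\omega$ from below, and \eqref{vol} then bounds it from above. Eventually
\begin{equation}\label{two}
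 C^{-1}\omega_E\le E^*\hat\omega\le C\omega_E
\end{equation}
at the points of the compact set that are mapped into $B_{1/2}$. Here $C$ depends only on $\Lambda$.

We claim that there is a Euclidean ball $\mathbb B$ about $0$, depending only on $\Lambda$, such that
\begin{equation}\label{dist}
 d(o,E(\xi,y))\le C|(\xi,y)|+o(1)\le\tfrac14
\end{equation}
eventually, uniformly on compact subsets of $\mathbb B\setminus\Sigma$.

Let $b>0$ be small. On $B_\tau$ we have $|y|,|z|,|\mu_{kl}|\le C\tau$. For small $\tau\le b$, Lemma \ref{small} shows that an $\eta(\tau)$-regular point of $B_\tau$ is eventually $E(\xi',y')$ with $|(\xi',y')|\le3b$. These points $(\xi',y')$ stay in a compact subset of $\C^4\setminus\Sigma$. Since $\Sigma$ has real codimension two, we can join them to $(\xi,y)$ by paths of length at most $|(\xi,y)|+4b$ inside a fixed compact subset of $\C^4\setminus\Sigma$. As long as the image of such a path stays in $B_{1/2}$, its length is controlled by \eqref{two}. If $\mathbb B$ and $b$ are small, it cannot leave $B_{1/2}$. As $b$ is arbitrary, \eqref{dist} follows.

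By Lemma \ref{reg}, a subsequence of $E^*\hat\omega$ converges smoothly on $\mathbb B\setminus\Sigma$ to a form $\omega_\infty$. It satisfies \eqref{two} and $\Ric(\omega_\infty)=-\lambda\omega_\infty$. By the same lemma it extends smoothly to $\mathbb B$, with interior bounds depending only on $\Lambda$. It is $T^2$-invariant, so it is diagonal at $0$. Write
\[
 \omega_\infty(0)=\sqrt{-1}\Bigl(\sum_{k=1}^3a_k^{-2}d\xi_k\wedge d\bar\xi_k+a_4^{-2}dy\wedge d\bar y\Bigr),\qquad C_\Lambda^{-1}\le a_k\le C_\Lambda .
\]
From \eqref{vol}, \eqref{dist} and $|\nabla h|\le C_0$ we obtain
\begin{equation}\label{ho}
 h(o)\to-2\log(a_1a_2a_3a_4).
\end{equation}

\smallskip
\emph{Step 2: proof of (1).}
Put $v_4=|y|$. Fix $k\in\{1,2,3,4\}$ and let $M(\tau)=\fint_{B_\tau}v_k$. By Lemmas \ref{integral} and \ref{small},
\begin{equation}\label{zero}
 \lim_{\tau\to0}\limsup M(\tau)=0 .
\end{equation}
Suppose that for some $\tau_0\le\frac14$ and $K$, and for every $\eta$, we eventually have $|\nabla v_k|\le K$ at the $\eta$-regular points of $B_{2\tau_0}$. The $L^2$ bound for $\nabla v_k$ then gives $\limsup\fint_{B_\tau}|\nabla v_k|\le K$ for each $\tau\le2\tau_0$. By Lemma \ref{std}(1) and (5), $\limsup|M(\tau)-M(\tau/2)|$ is at most an absolute constant times $K\tau$. Sum over dyadic $\tau$, use \eqref{zero}, and apply the mean value inequality to the subharmonic function $v_k$. This gives
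\begin{equation}\label{sup}
 \limsup\ \sup_{B_{\tau_0}}v_k\le C_*K\tau_0
\end{equation}
with an absolute constant $C_*$.

By Proposition \ref{grad} and Lemma \ref{integral}, we may first use \eqref{sup} with $K=C(\Lambda)$ and $\tau_0=2\theta$. So the $\eta$-regular points of $B_{2\theta}$ are eventually of the form $E(\xi,y)$ with $|(\xi,y)|\le C\theta$. If $\theta\le\theta_0(\Lambda)$, the convergence to $\omega_\infty$ shows that $|\nabla v_k|\le2a_k$ at these points. A second use of \eqref{sup} gives, eventually,
\[
 v_k\le3C_*\theta a_k\quad\text{on }B_\theta .
\]
For the frame in (1), the new value of $h(o)$ is $h(o)+2\log(a_1a_2a_3a_4)+o(1)$, which tends to $0$ by \eqref{ho}. The new $Z/W^2$ is at most $C\theta\le1$. The new $W/Z^2$ and $1/W$ tend to zero. Thus (1) holds with $\Lambda_0=\max(1,3C_*)$.

\smallskip
\emph{Step 3: proof of (2).}
Fix a small $b>0$, and take $\sigma\le b$ as in Lemma \ref{small}. Let $q\in B_{1/5}$ satisfy $|y|,v_k\le b_0$. If $b_0$ is small, Lemma \ref{mom}(2) and \eqref{roots} show that eventually $|y|,|z|,|\mu_{kl}|\le\sigma/2$ at $q$. Choose an $\eta(c\sigma)$-regular point $q'$ within distance $c\sigma$ of $q$. Lemma \ref{small} applies at $q'$, so $q'=E(\xi,y)$ with $|(\xi,y)|\le3b$. By \eqref{dist}, $d(o,q)\le Cb+o(1)<\frac1{10}$ for a suitable $b=b(\Lambda)$.

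The set in (2) therefore does not meet $\partial B_{1/6}$. Since $B_{1/6}\Subset D_{J,\ell}$, every connected subset of it containing $o$ lies in $B_{1/6}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We first fix the constants. Apply Proposition \ref{step} with $\Lambda=\Lambda_0$, and choose $\theta<1$ so small that $C_{\Lambda_0}\le\theta^{-1/100}$. Let $\eps_0$ be the resulting $\eps$.

Suppose that a $\Lambda_0$-bounded frame of level $j\ge1$ has $W/Z^2>\eps_0$. We replace it by the frame
\begin{equation}\label{switch}
 (r,\ Z,\ A_1^2,\ A_2^2,\ A_3^2)\quad\text{of level }j-1 .
\end{equation}
The new $y$ is the old $z$, and the new $v_k$ is the old $v_k^2$. The function $h$ increases by at most $3|\log(Z^2/W)|$, and $\Lambda_0^{-1}\le Z^2/W\le\eps_0^{-1}$. So \eqref{switch} is $\Lambda_1$-bounded for an absolute constant $\Lambda_1\ge\max(C_0,\Lambda_0)$.

Apply Proposition \ref{step} with $\Lambda=\Lambda_1$, and choose $\theta_1<1$ with $C_{\Lambda_1}\le\theta_1^{-1/100}$. Let $\eps_1$ be the resulting $\eps$. From now on
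\[
 0\le\delta\le\delta_0:=\min(\eps_0,\eps_1,10^{-3}).
\]
Call a frame \emph{standard of height $\ell$} if it is $\Lambda_1$-bounded and $(W,Z)=(e^\ell,e^{2\ell})$. The frame of Lemma \ref{initial} and the frame \eqref{switch} are standard.

\begin{lemma}\label{stage}
If $L_0$ is a large absolute constant, the following holds. A standard frame of level $j\ge1$, radius $r_j$ and height $\ell_j\ge L_0$ is followed by finitely many $\Lambda_0$-bounded frames of level $j$, and then by a standard frame of level $j-1$, radius $r_{j-1}$ and height $\ell_{j-1}$. Consecutive radii have ratio $\theta_1$, $\theta$ or $1$, and
\[
 \frac{\ell_j}6\le\ell_{j-1}\le\frac{\ell_j}4,\qquad \frac{\ell_j}2\le\log\frac{r_j}{r_{j-1}}\le\ell_j .
\]
\end{lemma}
\begin{proof}
Apply Proposition \ref{step}(1) once with $\theta_1$, and then repeatedly with $\theta$ as long as $W/Z^2\le\eps_0$. When the radius is $e^{-T}r_j$,
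\begin{equation}\label{drift}
 \log W\text{ and each }\log A_k\text{ have decreased by an amount in }[0.99T,1.01T].
\end{equation}
Hence $|\log(Z^2/W)-3\ell_j+5T|\le0.07T$. Each frame obtained has $Z^2/W\ge\Lambda_0^{-1}$, so $T\le0.61\ell_j+C$ and $\log W\ge0.38\ell_j-C$. The hypothesis on $1/W$ therefore holds throughout.

The process stops when $Z^2/W<\eps_0^{-1}$. At that moment $T\ge0.59\ell_j-C$ and $\log W\le0.42\ell_j+C$. Now apply \eqref{switch}. The new height is $\log Z=\frac12\log W+O(1)$, which lies between $0.19\ell_j-C$ and $0.21\ell_j+C$.
\end{proof}

Fix $J$. For $\ell\ge L_0$, start from the frame of Lemma \ref{initial}. Apply Lemma \ref{stage} until the level is $0$ or the height is below $L_0$. We call the resulting sequence of frames a \emph{chain}, and we fix one chain for each $\ell$. The next lemma chooses the outer parameter $\ell$ so that the inner geometry does not degenerate as $J\to\infty$.

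\begin{lemma}\label{shoot}
If $L_0$ is large, there is $L_1$ such that for every $J$, some $\omega_{J,\ell}$ has a chain that reaches level $0$ with $L_0\le\ell_0\le L_1$.
\end{lemma}
\begin{proof}
Call $\ell$ short if its chain ends with height below $L_0$, and long otherwise. Then $L_0$ is short and $6^JL_0$ is long. So some parameter lies in the closure of both classes. By the continuity in Lemma \ref{exist}, there are a short and a long parameter whose unrescaled balls $B'(d)$ and $B''(d)$ about $o$ satisfy
\[
 B'(d)\subset B''(2d),\qquad B''(d)\subset B'(2d)\qquad(d\le1).
\]

The last frame of the short chain has some radius $r'$ and height in $[L_0/6,L_0)$. By \eqref{uhat}, $G\le L_0+C$ on $B'(r')$. By Lemma \ref{integral}, this ball contains a point with $p\ge c$. At that point $|f_{-1}|=(Zp)^N\ge1$, provided $L_0$ is large.

The last frame of the long chain has some radius $r''$, and $N=1$, $W=e^{\ell_0}$, $Z=W^2$. The functions $x_k/A_k$ and $y$ are global coordinates, bounded on $B''(r'')$. Since $\hat u\ge-\delta\log W$, Lemma \ref{std}(3) and \eqref{vol} give
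\[
 C^{-1}\omega_E\le\hat\omega\le CW^\delta\omega_E\quad\text{on }B''(r''/2)
\]
in these coordinates. Let $d=cW^{-2/3}r''$ with $c$ small. Then $|f_{-1}|<1$ on $B''(4d)$, and $B''(d)$ contains a point $(0,0,0,w)$ with $|w|\ge c'W^{1/4}$.

Since $B'(2d)\subset B''(4d)$, the first fact forces $2d<r'$. Hence $(0,0,0,w)\in B'(r')$, where $G\le L_0+C$. Lemma \ref{escape} now bounds $|w|$, and therefore $\ell_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For each $J$ take the metric and chain of Lemma \ref{shoot}. A map $x_k\mapsto c_kx_k$ with $c_k>0$ and $c_1c_2c_3=1$ preserves all $f_j$ and equation \eqref{MA}. It transforms frames by $A_k\mapsto c_k^{1/N}A_k$. After applying such a map we may assume that $A_1=A_2=A_3$ in the last frame. Put $\tilde\omega_J=r_0^{-2}\omega$ and $\rho_j=r_j/r_0$. By Lemma \ref{stage}, for $1\le j\le J$,
\begin{equation}\label{sizes}
 4^jL_0\le\ell_j\le6^jL_1,\qquad \ell_j/2\le\log\rho_j\le2\ell_j .
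\end{equation}
In particular $r_0=1/\rho_J\to0$. By \eqref{switch}, \eqref{drift} and induction on $j$, the standard frame of level $j$ has $A_k\ge e^{\ell_j/3}$. Consequently it also has $A_k\le e^{2\ell_j}$.

Let $K\subset\C^4$ be a closed Euclidean ball about $o$. By \eqref{green}, $|f_j|\le e^{C_K2^j}$ on $K$. Thus, in the standard frame of level $j$, the functions $y$ and $v_k$ tend to zero on $K$ as $j\to\infty$, uniformly in $J$. Proposition \ref{step}(2) gives $j=j(K)$ with
\[
 K\subset B_{\tilde\omega_J}(o,\rho_j)\quad\text{for all }J\ge j.
\]
In the other direction, for each fixed $j$ the functions $x_k$ and $w=P_{j-1}(f_{j-1},f_j)$ are bounded on $B_{\tilde\omega_J}(o,\rho_j)$ independently of $J$. Applying Lemma \ref{std}(3) on the next larger ball, we get $\tilde\omega_J\ge c_K\omega_E$ on $K$.

By \eqref{MA}, $\det\tilde\omega_J=r_0^{-8}e^{\varphi-u}$. The last frame bounds $r_0^{-8}e^{\varphi(o)}$ from above. Lemma \ref{initial} gives $|\nabla\varphi|_{\tilde\omega_J}\le C_0r_0\to0$ on $B_{\tilde\omega_J}(o,\rho_J)$. So $\tilde\omega_J\le C_K\omega_E$ on $K$. By Lemma \ref{reg}, a subsequence converges in $C^\infty_{\rm loc}(\C^4)$ to a K\"ahler form $\tilde\omega$ with
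\[
 \det\tilde\omega=ce^{-u}
\]
for a constant $c>0$. Its metric balls about $o$ are bounded in $\C^4$, so it is complete. Its scalar curvature is $R=\Delta u$.

Fix $r\ge2$. For large $J$, the chain contains a $\Lambda_1$-bounded frame of some level $j\ge1$ whose radius $\rho$, measured by $\tilde\omega_J$, satisfies $2r\le\rho\le Cr$ and $\rho_{j-1}\le\rho\le\rho_j$. By \eqref{sizes} and Lemma \ref{stage}, $\log r\le C6^j$ and $\ell_j\le C\log r$. As $6<2^3$, we have
\[
 2^{-j}\le C(\log r)^{-1/3}.
\]
Lemma \ref{std}(1) and (2), together with \eqref{uhat} and Lemma \ref{integral}, give
\[
 r^2\fint_{B(o,r)}\Delta u\le C\fint_{B(o,3\rho/4)}|\hat u|\le C\delta2^{-j}\le C(\log r)^{-1/3}
\]
for the metric $\tilde\omega_J$. By \eqref{uhat} we also have $G\le C2^{-j}\ell_j\le C(\log r)^{2/3}$ on $B(o,r)$. Both estimates pass to the limit, and $u_0\le G+3$. Multiplying $\tilde\omega$ by a constant makes $c=1$.
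\end{proof}

\begin{proof}[Proof of Corollary \ref{false}]
Take $\delta=\delta_0$. A positive pluriharmonic function on $\C^4$ is constant, so the Ricci form $\delta\D u_0\ge0$ is not identically zero. For $n>4$, take the product with flat $\C^{n-4}$. A ball of radius $r$ in the product lies between the products of the balls of radii $r/2$ and $r$. By volume doubling, the bound on $k(r)$ persists.
\end{proof}

\begin{remark}\label{volume}
In a bounded frame and for fixed $(z,y)$, each $\operatorname{Re}\tau_k$ ranges over an interval of length at most $C+|\log p|$, and each $\operatorname{Im}\tau_k$ has period $2\pi/N$. So \eqref{vol} and \eqref{roots} give
\[
 \Vol_{\hat\omega}B_1\le CN^{-2}\int_{|y|,|z|\le C}|s|^{-\delta}(1+|\log p|)^2\le CN^{-2}.
\]
Hence the metrics of Theorem \ref{main} satisfy $\Vol B(o,r)\le Cr^8(\log r)^{-2/3}$.
\end{remark}

\section{K\"ahler manifolds with quasi-positive Ricci curvature}

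In this section $X$ is as in Theorem \ref{positive}, $n=\dim_\C X$, and $d$ is the distance from $o$. Give $L=K_X^{-1}$ the induced metric, whose curvature is $\Ric(\omega)\ge0$. Let $\mathcal H_m$ be the space of $L^2$ holomorphic sections of $K_X\otimes L^{m+1}=L^m$.

\begin{lemma}\label{many}
There is $c>0$ such that $\dim\mathcal H_m\ge cm^n$ for infinitely many $m$.
\end{lemma}
\begin{proof}
Choose a coordinate ball $\{|z|<1\}$ on which $\Ric>0$, and a cutoff $\zeta$ supported in it with $\zeta=1$ near $0$. For $0<\eps\le1$, the functions $\psi_\eps=\zeta\log((|z|^2+\eps)/2)\le0$ satisfy $\D\psi_\eps\ge-m_0\Ric(\omega)$ for a fixed integer $m_0$. Let $m=m_0(n+l)$ with $l\in\mathbb N$. With the extra weight $e^{-(n+l)\psi_\eps}$, the bundle $L^{m+1}$ has curvature at least $\Ric(\omega)$.

Let $P$ be a holomorphic section of $L^m$ on the ball. The form $\bar\partial(\zeta P)$ is supported where $\Ric>0$ and where $\psi_\eps$ is uniformly bounded. The $L^2$ estimate for semipositive bundles on complete K\"ahler manifolds \cite[Theorem VIII.6.1]{Dem} gives holomorphic sections $S_\eps$ with
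\[
 \int_X|S_\eps-\zeta P|^2e^{-(n+l)\psi_\eps}dV\le C
\]
uniformly in $\eps$. A limit as $\eps\to0$ lies in $\mathcal H_m$, and by Fatou's lemma it has the same $l$-jet as $P$ at $0$. Thus $\dim\mathcal H_m\ge\binom{n+l}{n}$.
\end{proof}

By Ni--Shi--Tam \cite[Theorem 1.2]{NST}, if $\Ric\ge0$ and $\int_1^\infty k(t)t^{-2}dt<\infty$, then $\Delta U=R$ has a solution with
\[
 U\le C(n)\Bigl(d\int_{2d}^\infty\frac{k(t)}{t^2}dt+\int_0^{2d}\frac{k(t)}t\,dt\Bigr).
\]
Hence there is $C_1=C_1(n)$ such that, for every $\kappa'>\kappa$,
\begin{equation}\label{U}
 U\le2C_1\kappa'\log(1+d)+C .
\end{equation}
Let $\mathcal N(r,\lambda)$ be the least number of balls of radius $\lambda$ needed to cover $B(o,r)$.

\begin{lemma}\label{few}
Let $\mathcal E\subset\mathcal H_m$ have finite dimension $D\ge1$, and put $a=(C_1\kappa'm+1)^{1/2}$. Then there are arbitrarily large $\lambda$ with $D\le C(n)\,\mathcal N(2a\lambda,\lambda/2)$.
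\end{lemma}
\begin{proof}
For $t\ge0$ equip $\mathcal E$ with the norm
\[
 \|S\|_t^2=\int_X|S|^2e^{mU-e^{-t}d^2}dV .
\]
Let $h(t)$ be the logarithm of the Gram determinant of a fixed basis. Let $\mathcal B_t=\sum_i|S_i|^2e^{mU-e^{-t}d^2}$, where $S_i$ is an orthonormal basis for $\|\cdot\|_t$. Then
\[
 \int_X\mathcal B_t\,dV=D,\qquad h'(t)=\int_Xe^{-t}d^2\,\mathcal B_t\,dV .
\]
By \eqref{U} and Hadamard's inequality, $h(t)\le DC_1\kappa'mt+C$. So $h'(t)\le Da^2$ for arbitrarily large $t$. For such $t$ and $\lambda=e^{t/2}$, at least half of the mass of $\mathcal B_t$ lies in $B(o,2a\lambda)$.

We have $\Delta\log|S|^2\ge-mR$ and $\Delta d^2\le4n$ weakly. So $F=|S|^2e^{mU-d^2/\lambda^2}$ satisfies $\Delta F\ge-4n\lambda^{-2}F$. Applying Lemma \ref{std}(4) to sections of unit norm gives
\[
 \mathcal B_t(q)\le C(n)/\Vol B(q,\lambda).
\]
Thus each ball of radius $\lambda/2$ carries mass at most $C(n)$, and the lemma follows.
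\end{proof}

\begin{proof}[Proof of Theorem \ref{positive}]
By the Bishop--Gromov inequality, $\mathcal N(2a\lambda,\lambda/2)\le C(n)a^{2n}$. If $\kappa=0$, we let $\kappa'\to0$ in Lemma \ref{few} and obtain $\dim\mathcal H_m\le C(n)$ for all $m$. This contradicts Lemma \ref{many}, so $\kappa>0$.

Now fix $\kappa'>\kappa$. The two lemmas give sequences $r_i\to\infty$ and $\theta_i\to0$ with
\begin{equation}\label{cover}
 \mathcal N(r_i,\theta_ir_i)\ge c\,\theta_i^{-2n}.
\end{equation}
Suppose that the volume growth is not Euclidean. A subsequence of $(X,r_i^{-2}g,o)$ then converges to a collapsed limit, whose Hausdorff dimension is at most $2n-1$ by \cite[Theorem 3.1]{CC97}. For any $\eta>0$, the closed unit ball of the limit is covered by finitely many balls with radii $\sigma_l$ such that $\sum_l\sigma_l^{2n}\le\eta$. For large $i$, the ball $B(o,r_i)$ is covered by corresponding balls of radii $2\sigma_lr_i$. Each of these is covered by at most $C(n)(\sigma_l/\theta_i)^{2n}$ balls of radius $\theta_ir_i$. Hence $\mathcal N(r_i,\theta_ir_i)\le C(n)\eta\,\theta_i^{-2n}$, which contradicts \eqref{cover} for small $\eta$.
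\end{proof}

\begin{thebibliography}{GPSS24}

\bibitem[BS91]{BS} E.~Bedford and J.~Smillie. Polynomial diffeomorphisms of $\C^2$: currents, equilibrium measure and hyperbolicity. \emph{Invent. Math.} 103 (1991), 69--99.

\bibitem[Bus82]{Bus} P.~Buser. A note on the isoperimetric constant. \emph{Ann. Sci. \'Ecole Norm. Sup.} 15 (1982), 213--230.

\bibitem[Caf90]{Caf} L.~Caffarelli. Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation. \emph{Ann. of Math.} 131 (1990), 135--150.

\bibitem[CC96]{CC96} J.~Cheeger and T.~Colding. Lower bounds on Ricci curvature and the almost rigidity of warped products. \emph{Ann. of Math.} 144 (1996), 189--237.

\bibitem[CC97]{CC97} J.~Cheeger and T.~Colding. On the structure of spaces with Ricci curvature bounded below. I. \emph{J. Differential Geom.} 46 (1997), 406--480.

\bibitem[CM97]{CM} T.~Colding and W.~Minicozzi. Harmonic functions on manifolds. \emph{Ann. of Math.} 146 (1997), 725--747.

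\bibitem[CR21]{CR} R.~Conlon and F.~Rochon. New examples of complete Calabi--Yau metrics on $\C^n$ for $n\ge3$. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54 (2021), 259--303.

\bibitem[CY75]{CY75} S.-Y.~Cheng and S.-T.~Yau. Differential equations on Riemannian manifolds and their geometric applications. \emph{Comm. Pure Appl. Math.} 28 (1975), 333--354.

\bibitem[CY80]{CY80} S.-Y.~Cheng and S.-T.~Yau. On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation. \emph{Comm. Pure Appl. Math.} 33 (1980), 507--544.

\bibitem[CZ03]{CZ} B.-L.~Chen and X.-P.~Zhu. On complete noncompact K\"ahler manifolds with positive bisectional curvature. \emph{Math. Ann.} 327 (2003), 1--23.

\bibitem[Dem12]{Dem} J.-P.~Demailly. \emph{Complex Analytic and Differential Geometry}. Online book, 2012.

\bibitem[DJ26]{DJ} Y.~Deng and R.~Ji. Complete K\"ahler manifolds with pinched Ricci curvature. arXiv:2610.40419.

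\bibitem[GPSS24]{GPSS} B.~Guo, D.~H.~Phong, J.~Song and J.~Sturm. Diameter estimates in K\"ahler geometry. \emph{Comm. Pure Appl. Math.} 77 (2024), 3520--3556.

\bibitem[HO94]{HO} J.~Hubbard and R.~Oberste-Vorth. H\'enon mappings in the complex domain I. \emph{Publ. Math. IH\'ES} 79 (1994), 5--46.

\bibitem[Li97]{PLi} P.~Li. Harmonic sections of polynomial growth. \emph{Math. Res. Lett.} 4 (1997), 35--44.

\bibitem[Li19]{Li19} Y.~Li. A new complete Calabi--Yau metric on $\C^3$. \emph{Invent. Math.} 217 (2019), 1--34.

\bibitem[Liu16]{Liu16} G.~Liu. On the volume growth of K\"ahler manifolds with nonnegative bisectional curvature. \emph{J. Differential Geom.} 102 (2016), 485--500.

\bibitem[Liu24]{Liu24} G.~Liu. Complete K\"ahler manifolds with nonnegative Ricci curvature. arXiv:2404.08537.

\bibitem[Liu25]{Liu25} G.~Liu. Complete K\"ahler manifolds with nonnegative Ricci curvature II. arXiv:2510.10600.

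\bibitem[LN26]{LN} G.~Liu and L.~Ni. Ricci pinching on complete K\"ahler manifolds. arXiv:2610.16563.

\bibitem[LS84]{LS} P.~Li and R.~Schoen. $L^p$ and mean value properties of subharmonic functions on Riemannian manifolds. \emph{Acta Math.} 153 (1984), 279--301.

\bibitem[LT91]{LT} P.~Li and L.-F.~Tam. The heat equation and harmonic maps of complete manifolds. \emph{Invent. Math.} 105 (1991), 1--46.

\bibitem[LZ26]{LZ} G.~Liu and B.~Zhu. Noncompactifiable K\"ahler threefolds with positive Ricci curvature. arXiv:2611.25716.

\bibitem[MSY81]{MSY} N.~Mok, Y.-T.~Siu and S.-T.~Yau. The Poincar\'e--Lelong equation on complete K\"ahler manifolds. \emph{Compositio Math.} 44 (1981), 183--218.

\bibitem[Ni98]{Ni98} L.~Ni. Vanishing theorems on complete K\"ahler manifolds and their applications. \emph{J. Differential Geom.} 50 (1998), 89--122.

\bibitem[Ni12]{Ni12} L.~Ni. An optimal gap theorem. \emph{Invent. Math.} 189 (2012), 737--761.

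\bibitem[NST01]{NST} L.~Ni, Y.~Shi and L.-F.~Tam. Poisson equation, Poincar\'e--Lelong equation and curvature decay on complete K\"ahler manifolds. \emph{J. Differential Geom.} 57 (2001), 339--388.

\bibitem[NT03]{NT} L.~Ni and L.-F.~Tam. Plurisubharmonic functions and the structure of complete K\"ahler manifolds with nonnegative curvature. \emph{J. Differential Geom.} 64 (2003), 457--524.

\bibitem[Sz19]{Sz19} G.~Sz\'ekelyhidi. Degenerations of $\C^n$ and Calabi--Yau metrics. \emph{Duke Math. J.} 168 (2019), 2651--2700.

\bibitem[Sz20]{Sz20} G.~Sz\'ekelyhidi. Uniqueness of some Calabi--Yau metrics on $\C^n$. \emph{Geom. Funct. Anal.} 30 (2020), 1152--1182.

\bibitem[Wan12]{YW} Y.~Wang. On the $C^{2,\alpha}$ regularity of the complex Monge--Amp\`ere equations. \emph{Math. Res. Lett.} 19 (2012), 939--946.

\bibitem[Wan26]{HW} H.~Wang. A dimension estimate for polynomial growth holomorphic functions. arXiv:2610.16174.

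\bibitem[XZ26]{XZ} T.~Xu and Z.~Zhang. On the structure of K\"ahler--Ricci shrinkers. arXiv:2610.28238.

\bibitem[Yau78]{Yau} S.-T.~Yau. A general Schwarz lemma for K\"ahler manifolds. \emph{Amer. J. Math.} 100 (1978), 197--203.

\end{thebibliography}
\end{document}
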